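# Recovering Seiberg–Witten and Donaldson invariants from a contact 5-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the Boothby–Wang contact 5-manifold over a minimal simply connected symplectic 4-manifold $X$ with $b^+>1$. We prove that the contact structure alone determines the homeomorphism type of $X$, its symplectic and canonical classes, and its Seiberg–Witten invariant up to one explicit twofold ambiguity. The ambiguity disappears modulo 2, for even Euler classes, and among Kähler surfaces. In the regular Sasakian case, the Donaldson invariants defined by contact instantons are therefore contact invariants.

## 1. Introduction

Let $(X,\omega)$ be a closed simply connected symplectic 4-manifold with $[\omega]$ integral. Its Boothby–Wang manifold is the circle bundle $\pi:M\to X$ with a connection form $\lambda$ such that $d\lambda=\pi^*\omega$. The contact structure is $\xi=\ker\lambda$. This is a regular $K$-contact manifold, and it is Sasakian when $X$ is Kähler.

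Baraglia and Hekmati [BH] constructed moduli spaces of contact instantons and raised the prospect of "Donaldson type invariants for contact 5-manifolds". By [BH, Proposition 2.8], irreducible $SO(3)$ contact instantons on $M$ are pulled back from $X$. So the invariants they define are the Donaldson invariants of $X$. The difficulty is that $X$ is the orbit space of the contact *form*. Do these invariants depend only on $\xi$? Smooth topology does not help: when $[\omega]$ is primitive, $M$ is determined by $b_2(X)$ and by whether $M$ is spin.

**Previous results.** Gauge theories on such 5-manifolds [BH, Wa, KLW] are attached to the Reeb foliation. Pan [Pa] approached contact invariance by path integrals. The strongest results I know on recovering $X$ from $\xi$ use curves of genus zero:

- Eliashberg, Givental and Hofer [EGH, Proposition 2.9.4] detect exceptional spheres.
- Hamilton [Ha] recovers the divisibility of the canonical class, with some exceptions.

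For Donaldson's related "four–six" question, Hirschi and Wang [HW] recover the Seiberg–Witten invariant from the symplectic deformation class of $X\times S^2$. They use a product formula, which is not available here.

Identify $H_2(X)$ with $H^2(X)$, and let $K$ be the canonical class. Let $SW(\beta)$ be the invariant of the spin$^c$ structure with determinant $2\beta-K$, normalized by $SW(0)=1$. Call $\beta$ *basic* if $SW(\beta)\ne0$. Its *area* is $\omega\cdot\beta$.

**Theorem 1.** *Let $(X_0,\omega_0)$ and $(X_1,\omega_1)$ be as above, with $b^+>1$ and $X_0$ minimal. Suppose their Boothby–Wang manifolds are contactomorphic, preserving coorientations. Then $X_1$ is minimal, and there is an orientation-preserving homeomorphism $X_0\to X_1$ identifying the symplectic classes and the canonical classes. Under this identification:*

*(a) $SW_1=SW_0$ if every basic class of $X_0$ other than $K$ has even area, for example if $[\omega_0]$ is divisible by 2.*

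*(b) $SW_1=SW_0$ if both manifolds are Kähler.*

*(c) In all cases $SW_1\equiv SW_0 \pmod 2$. Moreover, $SW_1$ is either $SW_0$ or one other function, explicitly determined by $SW_0$, $K$, $[\omega]$ and the intersection form.*

Witten's formula expresses the Donaldson invariants through $SW$ and the intersection form. It holds for simply connected projective surfaces with $p_g>0$ [GNY]. Thus (b) gives:

**Corollary 2.** *Suppose a closed contact 5-manifold carries two regular Sasakian structures whose orbit spaces are simply connected with $p_g>0$, one of them minimal. Then the Donaldson invariants defined by their contact instantons agree.*

Exotic smooth structures also give exotic contact structures.

**Corollary 3.** *There are infinitely many symplectic homotopy K3 surfaces, with the same cohomology ring, symplectic class and canonical class, whose Boothby–Wang manifolds are pairwise non-contactomorphic. These contact structures all lie in one almost contact class on $\#21(S^2\times S^3)$.*

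I do not know whether the second alternative in (c) occurs. Non-regular Reeb flows are not treated.

**Method.** A contactomorphism conjugates certain operators that count curves of all genera, as in symplectic field theory [EGH]. We construct these operators from relative Gromov–Witten invariants of closed 6-manifolds. The conjugating operator is unknown, and could mix the contributions of different curves. The main new step is a grading by *frequency*, defined by Toeplitz determinants, which every such conjugation respects. Positivity of intersections then isolates Taubes's curves.

## 2. Reduction to curve counts

Let $X$ be simply connected and symplectic with $b^+>1$. Fix a generic tame almost complex structure $J$. A class is *effective* if it is a sum, possibly empty, of classes of $J$-curves. By Taubes [Ta], $SW$ equals his Gromov invariant, basic classes are effective and satisfy $\beta^2=K\cdot\beta$, and
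$$SW(K-\beta)=(-1)^{(\chi+\sigma)/4}SW(\beta).$$
In particular $K$ is effective.

A simple curve $C$ of genus $g$ satisfies $K\cdot C\le g-1$ by genericity, and $2g-2\le C^2+K\cdot C$ by adjunction. Hence $C^2\ge0$, and so $K\cdot C\ge0$, unless $C$ is an exceptional sphere. Every simple $J$-sphere is therefore exceptional.

Now let $X$ be minimal. Then there are no $J$-spheres, and **effective classes intersect non-negatively**. By Riemann–Hurwitz, a connected nonconstant stable map of genus $g$ and class $\beta$ satisfies
$$0\le K\cdot\beta\le g-1. \tag{1}$$
Equality on the right forces an unbranched cover of a simple curve of index zero. Such maps are regular [GW]. Let $N_\beta$ be their signed count, weighted by $1/|\mathrm{Aut}|$.

Ionel and Parker [IP1, Theorem 4.5] express Taubes's invariant through these counts. With $\mu$ the Möbius function, put
$$T=\exp\sum_{\gamma^2=K\cdot\gamma=0}\ \sum_{m\ge1}\mu(m)N_\gamma t^{m\gamma}.$$
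Then, for $\beta^2=K\cdot\beta$,
$$SW(\beta)=[t^\beta]\Big(T\cdot\exp\sum_{\gamma^2=K\cdot\gamma>0}N_\gamma t^\gamma\Big). \tag{2}$$
The series $T$ has integer coefficients. The $N_\gamma$ in the second factor are integers, and no class is used twice in that factor in a contribution to (2).

Let $\mathcal N=\{\gamma\ne0:\gamma^2=K\cdot\gamma,\ N_\gamma\ne0\}$. Call $\gamma\in\mathcal N$ a *component* if $K-\gamma$ is a nonempty sum of elements of $\mathcal N$. Those summands are then components too.

Sections 3–7 prove the following.

**Theorem 4.** *Under the hypotheses of Theorem 1, $X_1$ is minimal and there is an isometry $H_2(X_0;\mathbb Z)\cong H_2(X_1;\mathbb Z)$ preserving $[\omega]$ and $K$. If $K\ne0$, there is a sign $c=\pm1$ such that*
$$N^0_\gamma=c^{\,\omega\cdot\gamma}N^1_\gamma \tag{3}$$
*for every component $\gamma$ of either manifold, and for every $\gamma\ne0$ with $\gamma^2=K\cdot\gamma=0$.*

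**Proof of Theorem 1.** Freedman's theorem realizes the isometry by a homeomorphism. If $K=0$, the only basic class is $0$, so assume $K\neq0$. By (3), the two manifolds have the same components. The values $SW_i(0)$ and $SW_i(K)$ agree.

Let $\beta\ne0,K$. Then $SW_i(\beta)=0$ unless $\beta^2=K\cdot\beta$ and both $\beta$ and $K-\beta$ are sums of components. When these conditions hold, only components contribute to (2). So each $SW_i$ is computed by the same rule from the values of $N^i$ on components. Since (2) is triangular with respect to area, $SW_0$ determines $N^0$ on $\mathcal N$. The two signs in (3) give the two alternatives in (c).

A component of least odd area would be basic, by (2). This proves (a).

Suppose $c=-1$. For a series $G$, let $\bar G$ and $G^{[n]}$ be obtained by $t^\beta\mapsto(-1)^{\omega\cdot\beta}t^\beta$ and $t^\beta\mapsto t^{n\beta}$ respectively. Möbius inversion gives $\sum N_\gamma t^\gamma=\sum_{n\geq1}\log T^{[n]}$, where the left side runs over $\gamma^2=K\cdot\gamma=0$. Hence (3) gives
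$$T_1=\bar T_0\cdot(T_0/\bar T_0)^{[2]}. \tag{4}$$
So $T_1\equiv T_0\pmod2$, and (2) gives the congruence in (c).

For (b), we use the known invariants of projective surfaces [FM]. A minimal surface of general type has only the basic classes $0$ and $K$, so (a) applies. Otherwise both surfaces are properly elliptic. Their basic classes lie on the ray of $K$, and by triangularity so does $\mathcal N$. Let $t$ correspond to the primitive class on this ray. Each $T_i$ is then a nonconstant polynomial of the form
$$\frac{(1-t^{ab})^n}{(1-t^a)(1-t^b)},\qquad n\ge2,\quad\gcd(a,b)=1.$$

We must exclude the case where $c=-1$ and the primitive class has odd area. In that case (4) fixes $1-t^j$ for even $j$, and replaces it by
$$(1-t^j)^{-1}(1-t^{2j})^3(1-t^{4j})^{-1}$$
for odd $j$. Some odd $j$ occurs in $T_0$ with nonzero exponent, so it has positive exponent in one of $T_0,T_1$. There it must be the largest index, $ab$. In the other series the largest index is then $4j$, with negative exponent. That is impossible for a polynomial. ∎

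**Proof of Corollary 3.** Take an elliptic K3 surface with fibre $F$ and an integral Kähler class satisfying $\omega\cdot F=1$. For each $a\in\mathbb Z$ there is a fibred knot of genus two with Alexander polynomial
$$\Delta_a=1+at-(2a+1)t^2+at^3+t^4$$
by [Bu]. Knot surgery [FS] gives a symplectic homotopy K3 surface $X_a$ with $K=4F$ and $T=\Delta_a(t^F)$. It is spin, hence minimal.

Perform the surgery without changing the volume. The degree-one map $X_a\to K3$ is an isomorphism on cohomology. The new symplectic class differs from the pullback of $[\omega]$ by a multiple of $F$, and equality of volumes makes this multiple zero. By [Ha], the Boothby–Wang manifolds are all $\#21(S^2\times S^3)$, with equivalent almost contact structures.

Suppose those of $X_a$ and $X_b$ are contactomorphic. Then either $\Delta_b=\Delta_a$, or (4) gives $\Delta_b=1-at-t^2+\cdots$. The latter forces $a=b=0$. If coorientations are reversed, apply the same argument to $(X_b,-\omega)$, which has the same polynomial. ∎

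## 3. The intertwining equation

Regard $\lambda_0,\lambda_1$ as contact forms for one cooriented contact structure on $M$. The Gysin sequence identifies $H_2(M)$ with $\omega_i^\perp\subset H_2(X_i)$.

For $i,j\in\{0,1\}$ and large $C$, take the region of the symplectization between $\lambda_j$ and $C\lambda_i$. Collapse the Reeb circles in its boundary. The result is a closed symplectic 6-manifold $W_{ij}$. It has disjoint divisors $D_+=X_i$ and $D_-=X_j$, whose normal bundles have Chern classes $\omega_i$ and $-\omega_j$.

A class $B$ with $n_\pm=B\cdot D_\pm$ has area $Cn_+-n_-$. It can be written uniquely as
$$B=A+n_+s_i-n_-s_j,\qquad A\in H_2(M;\mathbb Q),$$
where $s_i=\omega_i/\omega_i^2$ is placed in $D_+$ and $s_j=\omega_j/\omega_j^2$ in $D_-$. The manifold $W_{ii}$ is a $\mathbb P^1$-bundle over $X_i$. There the projection $\beta$ of $B$ has area $n_+-n_-$, and $A$ is its orthogonal projection $\beta^\perp$.

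We use relative Gromov–Witten theory [LR, IP2]; see [HLR, §3] for descendants. We take its standard properties as known:

- The invariants are deformation invariant and satisfy the degeneration formula.
- They may be computed from an almost complex structure adapted to the divisors, with or without an adapted Ruan–Tian inhomogeneous term.
- If the constrained moduli space consists of finitely many regular maps with smooth domain, the invariant is their signed count, weighted by automorphisms.

**Generating functions.** Let $\Lambda=\mathbb Q[H_2(M;\mathbb Q)]$, with monomials $Q^A$. Let $\Bbbk$ be the fraction field of $\Lambda\otimes\mathbb C$. For $k\ge1$ take variable classes $p_k\in H^*(X_i)$ and $q_k\in H^*(X_j)$. They record points of contact order $k$, called *ends*, with $D_+$ and $D_-$. Write
$$u_k=p_k,\quad u_{-k}=q_k,\quad \sum_{k\ne0}u_kz^k=x(z)+y(z)+w(z)\,\mathrm{pt},\quad D=z\frac d{dz},$$
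where $x,w$ are scalar and $y$ takes values in $H^2$.

The *level* of a monomial is the sum of its positive indices. Its *charge* is the sum of all its indices. Let $\mathcal P=\Bbbk[q][[p]]$ be the ring of series with finitely many monomials of each level. Let $\nabla_{p_k}$ and $\nabla_{q_k}$ denote $k$ times the gradient with respect to the Poincaré pairing $(\ ,\ )$.

The connected invariants of $(W_{ij},D_+\cup D_-)$ in nonzero classes form the series
$$\mathbf F_{ij}=\sum\frac{\hbar^{g-1}Q^A}{m!\,n!}\langle p_{k_1},\dots,p_{k_m}\mid q_{l_1},\dots,q_{l_n}\rangle_{g,B}.$$
Positivity of area and compactness show that $\mathbf F_{ij}\in\hbar^{-1}\mathcal P[[\hbar]]$, and that every monomial contains a $p$. Define $\mathbf H_i^\theta$ in the same way on $W_{ii}$, with one interior insertion $\theta$. This will be a class $\alpha\in H_2(M;\mathbb C)$, a point, or the descendant $\tau_1(\mathrm{pt})$.

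There are no rim tori, since $H_1(X_j)=0$. Cutting $W_{ik}$ along a multiple of $\lambda_j$ gives
$$e^{\mathbf F_{ik}}=e^{\mathbf F_{ij}}(p,\hbar\nabla_{p'})\,e^{\mathbf F_{jk}(p',q)}\big|_{p'=0}.$$
Derivatives are always placed on the right.

We have $\mathbf F_{ii}=\hbar^{-1}\sum(p_k,q_k)/k$. Indeed, these terms count the rational covers of fibres with two ends. For every other curve the pair $(\omega\cdot\beta,\ 2g-2+\#\text{ends})$ is lexicographically positive. This pair is additive under gluing, so a further term $F'$ minimizing it would satisfy $F'=2F'$.

Write $\mathbf F=\mathbf F_{01}=\sum\hbar^{g-1}F_g$. An insertion $\theta$ in $W_{01}$ can be moved into a copy of $W_{00}$ split off at the top, or a copy of $W_{11}$ split off at the bottom. Therefore
$$\mathbf H_0^\theta(p,\hbar\nabla_p)\,e^{\mathbf F}=\mathbf H_1^\theta(\hbar\nabla_q,q)\,e^{\mathbf F}. \tag{5}$$
The leading order of this equation involves the substitutions
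$$\sigma_0G=G(p,\nabla_pF_0),\qquad\sigma_1G=G(\nabla_qF_0,q).$$

**Lemma 5.** *Both $\sigma_0$ and $\sigma_1$ are isomorphisms between the corresponding rings $\mathcal P$.*

*Proof.* Let $\varphi(q)=\nabla_pF_0(0,q)$; its components are polynomials. The genus-zero part of the gluing formula that is linear in $p$ says that the corresponding map for $W_{10}$ is a two-sided inverse of $\varphi$. Filter $\mathcal P$ by degree in $p$. On the graded pieces, $\sigma_0$ is $\varphi^*$, and $\sigma_1$ is given by symmetric powers of the transposed Jacobian of $\varphi$. These maps are invertible, and the filtration is complete. ∎

## 4. Genus zero

Rational curves in fibres contribute
$$\sum_k(\theta p_k,q_k)\quad\text{for }\theta=\alpha,\mathrm{pt},\qquad\quad\tfrac16[z^0]x^3\quad\text{for }\theta=\tau_1(\mathrm{pt}).$$
These are the genus-zero relative invariants of $\mathbb P^1$ [OP]. For minimal $X_i$ there are no other genus-zero terms.

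**Minimality.** The idea here is that of [EGH]. Suppose $X_1$ has exceptional spheres, and let $k$ be their least area. Take the genus-zero part of (5) for $W_{10}$, set $q=0$, and extract the term linear in $p_k$. The side belonging to $X_0$ vanishes. For a constant vector $\epsilon\in H^*(X_1;\Bbbk)$ we obtain
$$(\mathrm{pt}\cdot p_k,\epsilon)=0,\qquad(\alpha p_k,\epsilon)+\sum_EQ^{E^\perp}(\alpha\cdot E)(p_k\cdot E)=0.$$
Here $E$ runs over exceptional spheres of area $k$. Its term counts the sections of $\mathcal O_E(k)$ vanishing to order $k$ at a prescribed point, which are unique up to scale.

The first equation says that $\epsilon$ has no $H^0$ part. Putting $p_k=\alpha$ in the second gives $\alpha\cdot E=0$ for all $\alpha\in\omega^\perp$. Thus $E$ is proportional to $\omega$, contradicting $E^2=-1$. So $X_1$ is minimal.

**Linearization.** For $\theta=\alpha$ or $\mathrm{pt}$, equation (5) now gives
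$$\delta_\theta F_0=0,\qquad \delta_\theta=\sum_{k\ne0}k\,(\theta u_k)\cdot\partial_{u_k}.$$
Consequently $\sigma_0$ and $\sigma_1$ commute with $\delta_\theta$, and $\varphi$ intertwines the linear vector fields $(q_k)\mapsto(k\theta q_k)$. It therefore preserves their common zero set
$$\mathrm{Fix}=\{q:\ q_k\in\Bbbk\omega\oplus H^4\text{ for all }k\}.$$

Let $B_{kl}$ be the Hessian of $F_0$ in $u_k,u_l$ at a point $(0,q)$ with $q\in\mathrm{Fix}$. Then
$$kB_{kl}(\theta a,b)+lB_{kl}(a,\theta b)=0. \tag{6}$$
Choose $\alpha$ with nonzero square on $X_0$. Apply (6) once with $\mathrm{pt}$ and twice with $\alpha$. This shows that $B_{kl}(\mathrm{pt},1)=0$ for $k,l>0$. It also shows that $B_{k,-l}(\mathrm{pt},1)\ne0$ requires $k\,\alpha^2_{X_0}=l\,\alpha^2_{X_1}$. The Hessian in $q$ alone vanishes.

The Jacobian of $\varphi$ along $\mathrm{Fix}$ is invertible and commutes with $(q_k)\mapsto(k\,\mathrm{pt}\cdot q_k)$. So the induced matrix on $H^0$ components, $kB_{k,-l}(\mathrm{pt},1)$, is invertible. Every row and column has a nonzero entry, which forces $\alpha^2_{X_0}=\alpha^2_{X_1}$. The matrix is therefore diagonal. Its entries $c_k$ are units in a polynomial ring over $\Lambda$, so they are monomials independent of $q\in\mathrm{Fix}$. By (6), for $v\in H^2$,
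$$B_{kl}(\mathrm{pt},1)=B_{kl}(1,\mathrm{pt})=\frac{c_{|k|}}{|k|}\delta_{k,-l},\qquad B_{kl}(v,\alpha)=(v\cdot\alpha)\frac{c_{|k|}}{|k|}\delta_{k,-l}. \tag{7}$$

Now use (5) with $\tau_1(\mathrm{pt})$. The genus-zero coefficient of $x_kx_lx_{-k-l}$ gives $c_{k+l}=c_kc_l$. Hence $c_k=c^k$ for some $c=nQ^A$ with $n\neq0$.

**The lattice.** Let $f=A+s_0-s_1\in H_2(W_{01})$, so that $f\cdot D_\pm=1$. The divisors contain no spheres. By positivity of area, every sphere in $W_{01}$ therefore meets $D_+$. Thus spheres of class $f$ are simple and cannot degenerate. For a generic adapted almost complex structure they form a closed oriented 4-manifold $Y$. By (7), both evaluation maps $e_\pm:Y\to D_\pm$ have degree $n$. In particular $n$ is an integer. The same holds for $W_{10}$, so the chain rule for $\varphi$ and its inverse gives $n=\pm1$.

Mayer–Vietoris gives
$$H^2(W_{01};\mathbb Z)=\{(a_0,a_1):\pi_0^*a_0=\pi_1^*a_1\},$$
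with $D_+=(\omega_0,0)$ and $D_-=(0,-\omega_1)$. Hence the annihilator of $f$ projects isomorphically onto each $H^2(X_i;\mathbb Z)$.

On the universal sphere bundle over $Y$, a class annihilating $f$ is pulled back from $Y$. So $e_+^*a_0=e_-^*a_1$, and the resulting isomorphism $H^2(X_0)\cong H^2(X_1)$ is an isometry. The classes
$$D_+-D_-=(\omega_0,\omega_1),\qquad K_{W_{01}}+D_++D_-=(K_0,K_1)$$
annihilate $f$, the second because $\dim Y=4$. So the isometry preserves $\omega$ and $K$. It then matches $s_0$ with $s_1$, which gives $A=0$ and $c=\pm1$.

This proves the first sentence of Theorem 4. From now on identify the two cohomology rings. Multiply the variables $p_k,q_k$ belonging to $X_1$ by $c^k$. Then (7) holds with $c_k=1$, and each term of $\mathbf H_1^\theta$ of class $\beta$ acquires the factor $c^{\,\omega\cdot\beta}$.

## 5. Frequencies

Fix $\alpha\in\omega^\perp\otimes\mathbb C$ with $\alpha^2=0$, such that an integral class $\beta$ satisfies $\alpha\cdot\beta=0$ only when $\beta\in\mathbb Q\omega$. If $\omega^\perp$ has rank at least three, a very general point of the null cone will do. Otherwise, since $b^+$ is odd, $\omega^\perp$ is positive definite of rank two, and any nonzero null vector will do.

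Choose a null vector $\alpha^*\in\omega^\perp\otimes\mathbb C$ with $\alpha\cdot\alpha^*=1$. Write
$$y=\eta\alpha+\eta^*\alpha^*+y',\qquad y'\perp\alpha,\alpha^*.$$
Give $\eta$ *weight* 0, give $x,w,y'$ weight 1, and give $\eta^*$ weight 2. Put $\partial_k=\partial/\partial\eta_k$. Then
$$\delta:=\delta_\alpha=\delta'+\delta'',\qquad\delta'=\sum kx_k\partial_k,\qquad\delta''=\sum k\eta_k^*\,\partial/\partial w_k.$$
These operators commute with each other and with every $\partial_k$. They raise weight by one. They also preserve each *block*, meaning the finite-dimensional span of the monomials with a given multiset of indices. Call a series *exact* if it lies in the image of $\delta$. This can be tested block by block.

**Lemma 6.** *If $G$ has weight $m$ and $\delta G=0$, then $\deg_\eta G\le2m$.*

*Proof.* We have $\delta'^{\,m+1}G=\pm\delta''^{\,m+1}G=0$. On each block, $\delta'$ is the raising operator of an $\mathfrak{sl}_2$ whose Cartan element acts by $\deg_x-\deg_\eta$. So $\delta'^{\,m+1}$ is injective where $\deg_\eta-\deg_x\ge m+1$. Finally, $\deg_x\le m$. ∎

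For $r\in\mathbb C$, let $I_{r,s}\subset\Bbbk[\partial_k:k\ne0]$ be the ideal generated by the minors of size $s+1$ of the Toeplitz matrix
$$(\partial_{i-j})_{i,j\in\mathbb Z},\qquad\text{with }\partial_0\text{ replaced by }r.$$
We think of a series killed by $I_{r,s}$ as having frequency $r$. We use three facts.

- $I_{r,1}$ kills each coefficient $[z^l]e^{r\eta(z)}$.
- $I_{0,s}$ kills every series of degree at most $s$ in $\eta$.
- If $I_{r,s}G=0$ and $I_{r',s'}G'=0$, then $I_{r+r',s+s'}(GG')=0$.

The last follows from the Leibniz rule and the expansion of a minor of a sum of two matrices.

We shall meet infinitely many frequencies at once. They remain independent as long as $s$ is bounded.

**Lemma 7.** *Fix $s$. Let $G_r$, for $r\in\mathbb C$, be power series in $\eta$ with $I_{r,s}G_r=0$. Suppose each monomial occurs in only finitely many $G_r$. If $\sum_rG_r=0$, then every $G_r$ is zero.*

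*Proof.* It suffices to prove this after setting $\eta_k=0$ for $|k|>n$, for each $n\ge2s$. Let $R=\Bbbk[\partial_k:0<|k|\le n]$. Let $\Theta=(\partial_{i-j})_{0\le i,j\le n}$, with zeros on the diagonal.

Suppose the family is nonzero. After applying an element of $R$, we may assume that its annihilator in $R$ is a prime ideal $\mathfrak p$. Put $A=R/\mathfrak p$. Let $A[t]$ act on the family, with $t$ acting on $G_r$ by $r$, and let $\mathfrak a$ be the annihilator. Then $\mathfrak a\cap A=0$, and $\mathfrak a$ contains the minors of size $s+1$ of $\Theta+t\,\mathrm{Id}$.

Over $\operatorname{Frac}A$, the ideal $\mathfrak a$ is therefore generated by a nonconstant polynomial. Each root $\tau$ satisfies $\operatorname{rank}(\Theta+\tau\,\mathrm{Id})\le s$. Since $n+1>2s$, there is only one such root. So the generator is $(t-\tau)^e$ with $\tau\in\operatorname{Frac}A$. A principal minor is monic in $t$, so $\tau$ is integral over $A$. Choose $0\ne a\in A$ with $aA[\tau]\subset A$ and $a(t-\tau)^e\in\mathfrak a$.

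For every $\phi\in\Bbbk[t]$, Taylor's formula gives
$$a^2\phi(\tau)\equiv\sum_{j<e}\phi^{(j)}(t)\,\frac{a^2(\tau-t)^j}{j!}\pmod{\mathfrak a}.$$
The left side lies in $A$. Multiply it by any $P\in A$, apply it to $\sum G_r=0$, and evaluate at $\eta=0$:
$$\sum_r\sum_{j<e}\frac{\phi^{(j)}(r)}{j!}\,\big(Pa^2(\tau-r)^jG_r\big)(0)=0.$$
The terms in parentheses vanish outside a finite set of $r$ that does not depend on $\phi$. Hermite interpolation gives $(Pa^2G_r)(0)=0$ for all $P$ and $r$. Thus $a^2$ annihilates the family, a contradiction. ∎

Call a family $(G_r)$ of formal series in all the variables *admissible* if, for every $m$, its parts $G_{r,m}$ of weight $m$ satisfy two conditions:

1. They lie in $\mathcal P$, and only finitely many contain a monomial of any given level.
2. They are killed by $I_{r,s}$ for some $s$ depending on $m$ but not on $r$.

Admissibility is preserved by derivatives and products. Frequencies add under products.

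**Lemma 8.** *(a) Let $r\ne0$. Suppose $S'$ has weight $m$ and $I_{r,s}\,\delta S'=0$. Then there is $S$ with $\delta S=\delta S'$ and $I_{r,s}S=0$. It is obtained from $S'$ by an operator that preserves charge and the degrees in $x$ and $w$, and lowers level by an amount bounded in terms of $m$ and $s$.*

*(b) Suppose $S\in\mathcal P$ and $\delta S=\sum G_r$ with $(G_r)$ admissible. Then $S=\sum S_r$ for an admissible family with $\delta S_r=G_r$. One can take $S_r=0$ whenever $r\ne0$ and $G_r=0$.*

*Proof.* (a) Let $\Delta$ be the principal minor on the indices $0,\dots,s$, divided by $r^{s+1}$. It preserves charge and has constant term 1. Put $S=(1-\Delta)^{2m+1}S'$. Then $\delta S=\delta S'$. For $P\in I_{r,s}$, Lemma 6 gives $\deg_\eta PS'\le2m$, so $PS=0$.

(b) Let $\ell$ be a linear functional on a block that vanishes on exact elements. Write $\ell(G)=(PG)(0)$, where $P$ is a finite sum of operations of this form: extract the coefficient of a monomial in $x,w,y',\eta^*$, then apply a polynomial in the $\partial_k$. Since $\delta$ commutes with the $\partial_k$, we have $P\delta=0$. Hence $\sum PG_r=0$, and Lemma 7 gives $\ell(G_r)=0$.

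So $G_r$ has a primitive supported in the same blocks as $G_r$. For $r\ne0$, apply (a) in each weight to obtain $S_r$. Put $S_0=S-\sum_{r\ne0}S_r$. Then $\delta S_0=G_0$. By Lemma 6, for suitable $s$, the elements of $I_{0,s}S_{0,m}$ have degree at most $2m$ in $\eta$. Laplace expansion shows that $I_{0,s+2m+1}$ kills $S_{0,m}$. ∎

**Lemma 9.** *For $g\ge1$, $r\ne0$ and $d\in\mathbb Z$, the series $[z^d]\big((D^2x)^ge^{r\eta}\big)$ is not in the image of $\delta'$.*

*Proof.* For a series homogeneous in $x$ and in $\eta$, substitute
$$x=z+z^{-1},\qquad\eta=\tau z+(1-\tau)z^{-1},$$
and integrate over $0\le\tau\le1$. Since $d\eta/d\tau=Dx$, this sends $\delta'S$ to $S|_{\tau=1}-S|_{\tau=0}$. Both terms vanish if $S$ has charge $d$, degree $g-1$ in $x$, and sufficiently large degree in $\eta$. But it sends $[z^d]\big((D^2x)^g\eta^n\big)$ to a positive number for all large $n\equiv d+g\pmod2$. ∎

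## 6. The higher-genus terms

Let $X$ be either manifold. Write $\mathbf H^\alpha=\sum\hbar^{g-1}H_{g,\beta}$, where $\beta$ is the projected class. In this section we omit the factor $c^{\,\omega\cdot\beta}$ on $X_1$.

**Proposition 10.** *For $g\ge1$:*

*(i) $H_{g,\beta}=0$ unless $\beta$ is effective and $K\cdot\beta\le g-1$. For fixed $g$, only finitely many $\beta$ of bounded area occur. Each monomial has charge $\omega\cdot\beta$ and satisfies $\deg_x-\deg_w=K\cdot\beta+1$.*

*(ii) $I_{\alpha\cdot\beta,\,s(g)}H_{g,\beta}=0$, for a constant $s(g)$ independent of $\beta$.*

*(iii) If $\beta\ne0$ and $K\cdot\beta=g-1$, then*
$$H_{g,\beta}=N_\beta\,Q^{\beta^\perp}(\alpha\cdot\beta)\,[z^{\omega\cdot\beta}]\big((D^2x)^ge^{\beta\cdot y}\big).$$

*Proof.* Part (i) follows from (1), compactness, and the dimension formula. With $n$ ends and one interior point, the complex virtual dimension is $n+1-K\cdot\beta$. For $\beta=0$ all insertions are evaluated at one point of $X$, so $\deg_y\le1$ and (ii) holds. Assume from now on that $\beta\ne0$.

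*An integral formula.* Let $L\to X$ be the line bundle with Chern class $\omega$, with its connection. Fix signed contact orders $a_1,\dots,a_n$ and insertions $v_1,\dots,v_n$, and put $a_0=0$. In the Picard stack of prestable curves with markings $z_0,\dots,z_n$, let $Z$ be the locus where the curve is smooth and the bundle is $\mathcal O(\sum a_jz_j)$. Its closure $\bar Z$ has codimension $g$.

Let $\mathcal M$ be the Ruan–Tian moduli space [RT] of $(J,\nu)$-maps to $X$ of genus $g$ and class $\beta$ with these markings. As usual, we pass to a finite cover of the Deligne–Mumford space and divide by its degree. There are no $J$-spheres, so $\mathcal M$ is compact and all its domains are stable. Pulling back $L$ gives a continuous map from $\mathcal M$ to the Picard stack. We claim that the relative invariant equals
$$\int_{\mathcal M}[\bar Z]\cdot \mathrm{ev}_0^*\alpha\cdot\prod_{j\geq1}\mathrm{ev}_j^*v_j. \tag{8}$$
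For algebraic targets, compare [JPPZ].

On the $\mathbb P^1$-bundle, use the horizontal lift of $\nu$ plus a vertical $\mathbb C^*$-invariant term. The latter changes the holomorphic structure on the pullback of $L$ by a $(0,1)$-form. Forms supported away from the special points span $H^1(\mathcal O)$ of the domain. Varying both terms therefore achieves transversality, on each stratum, to any given constraints in the Picard stack and in $X^{n+1}$.

By multilinearity, represent the insertions by generic cycles, taking the interior cycle in $M$. They cut $\mathcal M$ down to real dimension $2g$. The resulting space misses $\bar Z\setminus Z$ and meets $Z$ transversely.

A point of this intersection carries a meromorphic section with the prescribed divisor. The interior constraint fixes its scale, so we obtain exactly one relative map. The vertical linearized operator is complex linear, and its cokernel $H^1(\mathcal O)$ is the normal space of $Z$. So the relative map is regular, with the sign of the intersection.

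It remains to exclude degenerate relative maps. Their unstable components are covers of fibres with two special points. Suppose the stabilized domain has $k\ge1$ nodes, of which $h$ lie within a single level of the expanded target. Cutting the other nodes leaves $b$ connected pieces, of total genus $g-(k-h)+b-1$. The line bundle on each piece is prescribed. Together with the nodes, this imposes complex codimension $g+h+b-1$. If $h=0$ then $b\ge2$, so this codimension always exceeds $g$. Such maps therefore do not occur. If the stabilized domain is smooth, the interior constraint places it in the main level, and stability excludes other levels. This proves (8).

*Proof of (iii).* Here the unperturbed moduli space is regular, so we may use it in (8). Its domains are the index-zero curves $C$ with rational tails attached. There $\bar Z$ is the Abel–Jacobi locus $\mathcal O_C(\sum a_jz_j)\cong L|_C$, so we may integrate over $C^{n+1}$.

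A point insertion gives zero. An insertion $v\in H^2$ fixes one marking and contributes $v\cdot\beta$. The remaining $g$ markings contribute the degree of their Abel–Jacobi map $C^g\to\operatorname{Pic}(C)$, which is $g!\prod a_j^2$. Summing gives (iii).

*Proof of (ii).* By the main theorem of [BHPSS], $[\bar Z]$ is the codimension-$g$ part of the constant term in $\rho$ of
$$\sum_{\Gamma,b}\frac{\rho^{-h^1(\Gamma)}}{|\mathrm{Aut}\,\Gamma|}\,j_{\Gamma*}\Big[\prod_{j}e^{a_j^2\psi_j/2+a_j\xi_j}\prod_ve^{-\kappa_v/2}\prod_{(h,h')}\frac{1-e^{-b_hb_{h'}(\psi_h+\psi_{h'})/2}}{\psi_h+\psi_{h'}}\Big].$$
Here $\Gamma$ runs over prestable graphs with vertex degrees, and $(h,h')$ over its edges. The weighting $b$ is taken modulo $\rho$. It equals $a_j$ on the legs, sums to zero on each edge, and sums to the degree at each vertex. If $\xi$ is the Chern class of the universal line bundle, then $\xi_j$ is its value at $z_j$, and $\kappa_v$ is the fibre integral of $\xi^2$ at $v$.

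We need two features of this formula. Each term has at most $g$ edges and decorations of degree at most $g$. Its coefficient depends on the $a_j$ of undecorated legs only through their sums at the vertices.

Fix the insertions other than the $\eta$ variables. The splitting axiom [RT] writes each term of (8) as a finite sum of products of vertex integrals, with classes $\beta_v$ summing to $\beta$. Put $r_v=\alpha\cdot\beta_v$. Let $V(m)$ be a vertex integral with $m$ undecorated $\eta$ legs.

By the divisor equation, $V(m+1)-r_vV(m)$ is a combination of such integrals of lower $\psi$-degree. This holds for $m\ge3$. If $r_v\ne0$ it holds for all $m\ge0$, since a nonzero vertex then has positive genus. Hence
$$\sum_m V(m)\,t^m/m!=e^{r_vt}P_v(t),\qquad\deg P_v\le g+3.$$

There are at most $g+1$ vertices. So the coefficient in $H_{g,\beta}$ of any monomial in $x,w,y',\eta^*$ is a coefficientwise convergent linear combination of series
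$$P(\eta)\prod_v[z^{l_v}]e^{r_v\eta(z)},\qquad\sum r_v=\alpha\cdot\beta,$$
where $P$ is a monomial of degree at most $g+(g+1)(g+3)$. The three facts in Section 5 give (ii), with $s(g)=g+(g+1)(g+4)$. ∎

## 7. Proof of Theorem 4

Assume $K\ne0$, so that $K\cdot\omega>0$. We use (5) with $\theta=\alpha$, and write $H^i_{g,\beta}$ for the terms belonging to $X_i$.

Let $\mathcal Z$ be the locus $\eta^*=y'=w=0$. Restriction to $\mathcal Z$ takes $\delta$ to $\delta'$. By Lemma 9, the term in Proposition 10(iii) is therefore not exact when $N_\beta\,(\alpha\cdot\beta)\ne0$.

### Step 1. Removing exact terms

We may assume that *every $H^i_{g,\beta}$ with $\alpha\cdot\beta\ne0$ is either zero or not exact*, while retaining (5), $F_0$ and Proposition 10.

To arrange this, proceed by induction on $g$. For each exact term of genus $g$ and nonzero frequency, Lemma 8(a) provides a primitive $U_\beta$ killed by $I_{\alpha\cdot\beta,s(g)}$. It has charge $\omega\cdot\beta$ and satisfies $\deg_x-\deg_w=K\cdot\beta$. The charge condition ensures that $\sum U_\beta\in\mathcal P$.

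Conjugate $\mathbf H_i^\alpha(p,\hbar\nabla_p)$ by $e^{\mathbf U}$, where $\mathbf U=\hbar^{g-1}\sum U_\beta(p,\hbar\nabla_p)$. The commutator with the genus-zero part removes the chosen terms. All other new terms have higher genus. They arise from iterated commutators of terms of positive genus.

In such a commutator, classes, frequencies, charges and $\deg_x-\deg_w$ add, and the genus is at least the sum of the genera. Thus (i) and (ii) persist, with larger constants $s(g)$. A new term of genus $g'$ and class $\beta'$ has $K\cdot\beta'\le g'-2$, so (iii) is unaffected.

For $i=0$, preserve (5) by replacing $e^{\mathbf F}$ with $e^{\mathbf U}e^{\mathbf F}$. This equals $e^{\mathbf F(1)}$, where $\mathbf F(0)=\mathbf F$ and
$$\frac{d\mathbf F(t)}{dt}=e^{-\mathbf F(t)}\,\mathbf U\,e^{\mathbf F(t)}\in\hbar^{g-1}\mathcal P[[\hbar]].$$
This equation is solved recursively in genus, and leaves $F_0$ fixed. For $i=1$ use the transposed operators in $q$. The successive changes converge $\hbar$-adically.

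Put $H^i_{g,r}=\sum_{\alpha\cdot\beta=r}H^i_{g,\beta}$. The classes in this sum differ by multiples of $\omega$, so the summands have distinct charges. Hence, for $r\neq0$, a nonzero $H^i_{g,r}$ is not exact.

### Step 2. Substitution preserves frequency

By Lemma 6, the weight-$m$ part of $F_0$ has degree at most $2m$ in $\eta$. In particular, $F_0$ is admissible of frequency zero. We need more detail in low weight.

- The weight-zero part vanishes.
- In weight one, $\delta F_0=0$ forces the coefficients of the $w_k$ to vanish, and those of the $y'_k$ to be constant.
- In weight two, let $G$ consist of the terms $\eta_k^*f_k(\eta)$, and $G'$ of the terms $x_lw_kh_{kl}(\eta)$. Then $\delta'G'=0$ and $\delta'G+\delta''G'=0$. So $\delta'^{\,2}G=0$. Hence the $f_k$ are affine and the $h_{kl}$ are constant.

Combine this with (7) and $\varphi(0)\in\mathrm{Fix}$. For each variable $u_k$ replaced by $\sigma_0$ or $\sigma_1$, we get
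$$x_k\mapsto x_k+O(x^2),\qquad y_k\mapsto\eta_k\alpha+\epsilon_k+O(x)\qquad\text{on }\mathcal Z. \tag{9}$$
Here $\epsilon_k\in\Bbbk\omega$ is constant, and $\epsilon_k=0$ for $k>0$.

We claim that $(\sigma_i\partial^IH^i_{g,r})_r$ is admissible for every multi-index $I$ in the substituted variables. The bound $s$ in weight $m$ depends only on $m$, $g$ and $|I|$.

Expand in a Taylor series about the values $u_k=\eta_k\alpha+\epsilon_k$ of the substituted variables. Each Taylor coefficient is killed by $I_{r,s(g)}$. The increments of $x$ and $y$ have positive weight, so at most $m$ of them occur in weight $m$.

Every monomial of $\partial^IH^i_{g,r}$ has $\deg_w<\deg_x+|I|$, and every $x$ contributes positive weight after substitution. So at most $m+|I|$ increments of $w$ occur. All increments have bounded degree in $\eta$ in bounded weight. This gives the bound on $s$. The finiteness condition follows from Proposition 10(i) and the area inequality $Cn_+>n_-$.

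### Step 3. Separating the equation by frequency

Let $\Gamma_i\subset\mathbb Z_{>0}\times\mathbb C$ be the semigroup generated by $(1,0)$ and the pairs $(g,r)$ with $r\ne0$ and $H^i_{g,r}\ne0$. Let $\Gamma$ be generated by $\Gamma_0$ and $\Gamma_1$. Call an element *indecomposable* if it is not a sum of two elements of $\Gamma$.

For $g\geq1$, the genus-$g$ part of (5), divided by $e^{\mathbf F}$, reads
$$\delta F_g+\sum_r\big(\sigma_0H^0_{g,r}-\sigma_1H^1_{g,r}\big)+E_g=0. \tag{10}$$
Here $E_g$ is a sum of contractions of $\sigma_i\partial^IH^i_{g',r'}$ with nonempty products $\prod_j\partial^{I_j}F_{h_j}$. The $I_j$ are nonempty and partition $I$, and
$$g'\ge1,\qquad |I_j|+h_j-1\ge1,\qquad\sum_j(|I_j|+h_j-1)=g-g'.$$
In particular, every $h_j$ is less than $g$.

We show by induction that $F_g$ is the sum of an admissible family whose frequencies $r$ satisfy $(g,r)\in\Gamma$. By Step 2 and the inductive hypothesis, $E_g$ is the sum of an admissible family. The contraction sums are finite in each weight and level. For $i=0$ the factor containing $H$ bounds the contracted indices, and for $i=1$ the factors containing $F$ bound them.

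Every frequency $r$ of $E_g$ has $(g,r)$ decomposable in $\Gamma$. Lemma 8(b), applied to (10), completes the induction. It also shows:
$$\sigma_0H^0_{g,r}-\sigma_1H^1_{g,r}\ \text{ is exact whenever }(g,r)\text{ is indecomposable.} \tag{11}$$

Let $(g,r)$ be indecomposable with $r\ne0$. At least one $H^i_{g,r}$ is nonzero. If the other were zero, then (11) and Lemma 5 would make the first exact, contradicting Step 1. So every indecomposable lies in both semigroups, and
$$\Gamma_0=\Gamma_1=\Gamma.$$

### Step 4. Isolating a component

By Proposition 10(i), if $(g,r)$ is a sum of $k$ generators of $\Gamma_i$, then there is an $X_i$-effective class $\beta$ with
$$\alpha\cdot\beta=r,\qquad K\cdot\beta\le g-k. \tag{12}$$

Let $\gamma$ be a component of $X_0$; the argument for $X_1$ is the same. Put $g=K\cdot\gamma+1$ and $r=\alpha\cdot\gamma$. We have
$$\gamma\cdot(K-\gamma)=0<\omega\cdot(K-\gamma).$$
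So $\gamma$ is not proportional to $\omega$. Hence $r\ne0$ and $(g,r)\in\Gamma$.

A class $\beta$ with $\alpha\cdot\beta=r$ and $K\cdot\beta\le g-1$ has the form $\gamma-m\omega$ with $m\ge0$ rational. If $m>0$, it meets the effective class $K-\gamma$ negatively, so it is not effective on $X_0$. By (12), $(g,r)$ is indecomposable in $\Gamma_0=\Gamma$. Also $H^0_{g,r}=H^0_{g,\gamma}$.

Now write $K-\gamma=\sum\gamma_j$ as a sum of components of $X_0$. Each pair $(K\cdot\gamma_j+1,\ \alpha\cdot\gamma_j)$ lies in $\Gamma=\Gamma_1$. By (12), some nonzero class $\gamma_j-m_j\omega$ with $m_j\ge0$ is effective on $X_1$. Their sum is a nonzero effective class $\beta'=K-\gamma-m'\omega$, with $m'\ge0$. For $m>0$,
$$(\gamma-m\omega)\cdot\beta'=-m'\,\omega\cdot\gamma-m\,\omega\cdot\beta'<0.$$
So $\gamma-m\omega$ is not effective on $X_1$ either, and $H^1_{g,r}=H^1_{g,\gamma}$. By (11),
$$\sigma_0H^0_{g,\gamma}-\sigma_1H^1_{g,\gamma}\quad\text{is exact.} \tag{13}$$

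Statement (13) also holds, with $g=1$, for every $\gamma\ne0$ with $\gamma^2=K\cdot\gamma=0$. Indeed, $r\ne0$ because $\omega^2>0$, and every element of $\Gamma$ of genus one is indecomposable. Moreover, $\gamma$ is the only class of frequency $r$ orthogonal to $K$.

Finally, put $d=\omega\cdot\gamma$. Restrict (13) to $\mathcal Z$ and take the part of degree $g$ in $x$ and charge $d$. Use (9) and Proposition 10(iii). Terms involving the constants $\epsilon_k$ have charge greater than $d$, so they drop out. We find that
$$\big(N^0_\gamma-c^{\,d}N^1_\gamma\big)\,r\,Q^{\gamma^\perp}\,[z^d]\big((D^2x)^ge^{r\eta}\big)$$
lies in the image of $\delta'$. By Lemma 9, $N^0_\gamma=c^{\,d}N^1_\gamma$. This is (3), and Theorem 4 is proved. ∎
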